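\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\D}{\mathrm{D}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\qi}{\mathbf{i}}
\newcommand{\qj}{\mathbf{j}}
\newcommand{\qk}{\mathbf{k}}
\newcommand{\de}{\delta}
\newcommand{\ls}{\lesssim}
\newcommand{\gs}{\gtrsim}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\rmax}{\widetilde{\max}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\title{Sharp Kakeya maximal estimates for planes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the Kakeya maximal operator for planes whose directions lie in an $(n-2)$--dimensional submanifold of $\Gr(n,2)$. For every $n\ge4$, under an open and dense condition on the tangent spaces of the manifold, we prove that its norm on $L^{n/2}$ is $O(\de^{-\epsilon})$. The exponent is best possible, whereas slicing and the Kakeya maximal theorem for lines give only $L^{n-1}$. We also prove the sharp $L^{n/k}$ estimate for an open class of families of $k$--planes, and we find the critical exponent of every nondegenerate linear family of planes. The proofs use the quaternionic Monge--Amp\`ere equation.
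\end{abstract}

\maketitle

\section{Introduction}

A {\it plate} parallel to $\pi\in\Gr(n,k)$ is the $\de$--neighbourhood of a translate of the unit disc in $\pi$. The {\it Kakeya maximal function} $f^*_\de(\pi)$ is the supremum of the averages of $|f|$ over these plates. Let $\M\subset\Gr(n,k)$ be a smooth submanifold of dimension $m=n-k$, which is just enough for its planes to fill an open set. We say that $\M$ satisfies $K(p)$ if
$$
\|f^*_\de\|_{L^p(\M_0)}\le C_{\epsilon,\M_0}\,\de^{-\epsilon}\|f\|_{L^p(\R^n)},\qquad 0<\de<1,
$$
for all $\epsilon>0$ and all compact $\M_0\subset\M$. The statement gets stronger as $p$ decreases. Testing it on a ball of radius $\de$ shows that $p\ge n/k$ is necessary.

When $k=1$, the estimate $K(n)$ is the Kakeya maximal conjecture. C\'ordoba \cite{co} proved it in the plane, and Bourgain \cite{bo} and Wolff \cite{wo} made early progress in higher dimensions. Wang and Zahl \cite{wz} proved the Kakeya set conjecture in $\R^3$. The maximal conjecture in all dimensions follows from OpenAI's recent proof of the local smoothing conjecture \cite{oa}; see also \cite{xw}.

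The problem for $k=2$ is due to Rogers \cite{ro}. Under a curvature condition on $\M$, he showed that a set in $\R^4$ containing a translate of each $\pi\in\M$ has dimension at least $7/2$. He asked for the sharp bounds and suggested studying the maximal function. Lai, Pang, Sethi and Wang \cite{lpsw} have now obtained full dimension for planes of codimension two.

A tangent vector to $\M$ at $\pi$ is a linear map $\pi\to\pi^\perp$. Evaluation at $t\in\pi$ therefore maps $T_\pi\M$ to $\pi^\perp$, and both spaces have dimension $m$. We call the determinant $\Delta_\pi(t)$ of this map the {\it focal form}. It is a form of degree $m$ on $\pi$, defined up to a nonzero factor. If no $\Delta_\pi$ vanishes identically, then slicing the plates into tubes and applying the theorem for lines gives $K(n-k+1)$. For planes this is $K(n-1)$, and the exponent is about twice the necessary one. Our main result closes the gap.

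\begin{theorem}\label{planes}
Let $k=2$ and $n\ge4$. Suppose that, for each $\pi\in\M$, the form $\Delta_\pi$ is nonzero and has no repeated real linear factor. Then $\M$ satisfies $K(n/2)$.
\end{theorem}

The hypothesis holds for an open dense set of tangent spaces. For general $k$ we prove the following.

\begin{theorem}\label{kplanes}
Suppose that, for each $\pi\in\M$ and each nonzero linear map $\Lambda:\R^3\to\pi$, the form $\Delta_\pi(\Lambda s)$ is not a polynomial multiple of $|s|^2$. Then $\M$ satisfies $K(n/k)$.
\end{theorem}

This hypothesis is also open, and it implies that $\Delta_\pi$ has no real zero other than the origin. When $3k\le2m$, it holds for almost every tangent space with that property. We will see that the absence of real zeros is not enough by itself when $k\ge3$.

Repeated factors can change the exponent. For linear families we determine how. Given real $m\times m$ matrices $A_1,\dots,A_k$, write $A(t)=\sum t_jA_j$, and suppose that $\det A(t)\not\equiv0$. Let $\M_A$ consist of the planes $\{(t,A(t)a):t\in\R^k\}$ with $a\in\R^m$.

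\begin{theorem}\label{linear}
Suppose that the $A_j$ commute, so that $\det A(t)$ is a product of complex linear forms. For a subspace $L\subsetneq\R^k$, let $m_L$ be the number of these factors that vanish on $L$, counted with multiplicity. Then $\M_A$ satisfies $K(p)$ if and only if
$$
p\ge p_A:=1+\max_L\frac{m_L}{\codim L}.
$$
\end{theorem}

When $k=2$ a change of the parameter $a$ makes the matrices commute. Thus every such linear family of planes has critical exponent $\max(n/2,r+1)$, where $r$ is the largest multiplicity of a real linear factor of $\det A(t)$.

These estimates also apply to sets that contain only a fractal part of each plane.

\begin{corollary}\label{dim}
Let $\M$ be as in Theorem~\ref{planes} or~\ref{kplanes}, and let $0<s\le k$. If $F\subset\R^n$ meets a translate of each $\pi\in\M$ in a set of Hausdorff dimension at least $s$, then $\dim_H(F)\ge ns/k$.
\end{corollary}

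The idea of using the quaternionic Monge--Amp\`ere equation for problems of Kakeya type belongs to \cite{oa}. We know that manuscript only through later descriptions of it, and we use no result from it. The case $k=1$ of our argument, which proves the Kakeya maximal conjecture, is not claimed as new. The outline resembles the polynomial method of Dvir \cite{dv} and of Ellenberg, Oberlin and Tao \cite{eot}. A plurisubharmonic function takes the place of the polynomial, and its Monge--Amp\`ere mass takes the place of the $n$th power of the degree.

To reach the exponent $n/k$, we measure a subset of a $k$--plane by a second, $k$--dimensional, Monge--Amp\`ere mass. Integration by parts moves this mass far away, where the translations of the planes are negligible. There we dominate the whole family of planes by the Hessian of one bounded function. Most of the work goes into constructing that function near the directions in which the planes focus.

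Sections~\ref{quat} and~\ref{geom} contain the preliminaries, and Section~\ref{main} the main argument. We prove the estimates in Section~\ref{proofs} and discuss sharpness in Section~\ref{sharp}.

\section{Quaternionic preliminaries}\label{quat}

Throughout, $\gamma\in(0,1/2)$ is a small fixed exponent. The constants in $\ls$ and $\approx$ may depend on $n$, $\gamma$ and the family of planes. They never depend on the small scales $\de,\eta,\kappa,\sigma$ or on the large scale $R$. The scale $R$ is chosen last and will tend to infinity.

Scalars act on $\HH^n$ from the left. The inner product is $\langle v,\xi\rangle=\operatorname{Re}v\xi^*$, where $v\xi^*=\sum v_l\bar\xi_l$. We write
$$
z=z^0+\qi z^1+\qj z^2+\qk z^3,\qquad z^\circ=z^0+\qi z^1+\qj z^2,\qquad z'=\qi z^1+\qj z^2,
$$
with $z^\alpha\in\R^n$, and we set $\E^n=\{z:z^3=0\}$. Real linear maps act on each component $z^\alpha$.

A real quadratic form on $\HH^n$ is {\it hermitian} if it is invariant under multiplication by unit quaternions. Examples are $I(v)=|v|^2$ and, for a real function $u$,
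$$
\LL u(v)=\sum_e d^2u(ev,ev),\qquad \Gamma u(v)=\sum_e\big(du(ev)\big)^2,
$$
where $e$ runs over $1,\qi,\qj,\qk$. We say that $u$ is {\it psh} (plurisubharmonic) if it is smooth and $\LL u\ge0$. The regularised maximum $\rmax$ of two psh functions is psh. It is within any prescribed small amount of the maximum, and it equals the maximum wherever the two functions differ by more than that amount.

The eigenvalues of a hermitian form $H$ come in groups of four. The Moore determinant $\det H$ is the product of one from each group, so $(\det H)^4$ is the ordinary determinant. It is a polynomial of degree $n$ in $H$. We denote its polarisation by $\D(H_1,\dots,H_n)$, and $H[j]$ means that $H$ is repeated $j$ times. We use the following facts. The first four are in Alesker \cite{al1}, and the last is in \cite{al2} (see also \cite{zh}).
\begin{enumerate}
\item[(D1)] $\D$ is nonnegative when all of its arguments are nonnegative.
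\item[(D2)] On $\HH^k\times\HH^m$, with variables $(h,y)$, the number $\D(H_1,\dots,H_k,|y|^2[m])$ is a fixed positive multiple of $\D(H_1|_{\HH^k},\dots,H_k|_{\HH^k})$.
\item[(D3)] For smooth $u_2,\dots,u_n$, the operator $u\mapsto\D(\LL u,\LL u_2,\dots,\LL u_n)$ has the form $\operatorname{div}(T\nabla u)$, with $T$ symmetric.
\item[(D4)] If $u_1,\dots,u_n$ are psh on a ball of radius $2$, then the integral of $\D(\LL u_1,\dots,\LL u_n)$ over the concentric unit ball is $\ls\prod\sup|u_j|$.
\item[(D5)] If $\Omega$ is a ball and $F\in C^\infty(\overline\Omega)$ is positive, then there is a psh function $u\in C^\infty(\overline\Omega)$ with $\det\LL u=F$ and $u=0$ on $\partial\Omega$.
\end{enumerate}

If $u_1,\dots,u_n$ vanish on $\partial\Omega$, and $\nu$ is the outward normal, then
\begin{equation}\label{bdry}
\int_\Omega\D(\LL u_1,\dots,\LL u_n)=c_\Omega\int_{\partial\Omega}\prod_j\partial_\nu u_j,\qquad c_\Omega>0.
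\end{equation}
Indeed, by (D3) the left side is $\int_{\partial\Omega}\partial_\nu u_1\,\D(|v\nu^*|^2,\LL u_2,\dots,\LL u_n)$. By (D2) only the restrictions of the $\LL u_j$ to $(\HH\nu)^\perp$ matter, and each is a fixed positive multiple of $(\partial_\nu u_j)I$.

Since $\sum_e\langle ev,\xi\rangle^2=|v\xi^*|^2$, we have, for any real linear map $T$,
\begin{equation}\label{basic}
\begin{aligned}
N&=|Tz^\circ|^2: &\LL N&=6|Tv|^2, &\Gamma N&\le4N|Tv|^2,\\
N&=|z'|^2: &\LL N&=4|v|^2, &\Gamma N&\le4N|v|^2.
\end{aligned}
\end{equation}
Also $\LL\phi(N)=\phi'(N)\LL N+\phi''(N)\Gamma N$. Hence $-(r^2+|z^\circ|^2)^{-1/2}$ is psh. Moreover, if $N\ge0$ is psh and $\Gamma N\le(1+\gamma)N\LL N$, then
\begin{equation}\label{power}
\LL(N+\sigma^2)^\gamma\ge\gamma^3(N+\sigma^2)^{\gamma-1}\LL N.
\end{equation}

Fix a large constant $C_0$, and let $\Omega\subset\HH^n$ be the ball of radius $4C_0R$ about the origin. To an ellipsoid $B=\{x\in\R^n:|T(x-c)|\le1\}$ we associate the set
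$$
\widehat B=\{z\in\HH^n:|T(z^\circ-c)|\le1,\ |z^3|\le C_0R\}.
$$
We use the same notation in $\HH^k$. The {\it mass} of $u$ is $M(u)=\int_\Omega\det\LL u$.

\begin{lemma}\label{potential}
Let $B_j\subset B(0,r)$ be finitely many ellipsoids, and let $R$ be sufficiently large. There is a psh function $u$ on $\overline\Omega$, vanishing on $\partial\Omega$, such that
$$
u\le-1\ \text{ on each }\widehat B_j,\qquad -\frac{10r}{\sqrt{r^2+|z^\circ|^2}}\le u\le0,\qquad M(u)\ls R^n\sum_j|B_j|.
$$
\end{lemma}

\begin{proof}
Let $\psi_j=|T_j(z^\circ-c_j)|^2+|z^3|^2/(C_0R)^2-4$. For large $R$, the set $\{\psi_j\le0\}$ lies in $\Omega$ and has volume $\ls R^n|B_j|^3$. Also $\LL\psi_j\le7|T_jv|^2$, so $\det\LL\psi_j\ls|B_j|^{-2}$. Choose a smooth $F>0$ with $F>\det\LL\psi_j$ on $\{\psi_j\le0\}$ for every $j$, and with $\int_\Omega F\ls R^n\sum|B_j|$. Let $u_0\le0$ be the solution given by (D5).

If $u_0-\psi_j$ had a positive maximum on $\{\psi_j\le0\}$, it would be attained in the interior. There we would have $0\le\LL u_0\le\LL\psi_j$, contrary to the choice of $F$. Thus $u_0\le\psi_j\le-2$ on $\widehat B_j$. Now take
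$$
u=\rmax\big(u_0,-10r(r^2+|z^\circ|^2)^{-1/2}\big).
$$
On $\widehat B_j$ we have $|z^\circ|\le2r$, so $u\le-1$. Near $\partial\Omega$ we have $u=u_0$. Hence $u\le0$ by the maximum principle, and $M(u)=M(u_0)$ by \eqref{bdry}.
\end{proof}

The next lemma is a local version of an inequality of Cegrell \cite{ce}.

\begin{lemma}\label{holder}
Let $u$ be psh on $\overline\Omega$ and vanish on $\partial\Omega$. Let $B_j\subset B(0,r)$ be finitely many ellipsoids, where $r\approx1$, and let $U=\bigcup\widehat B_j$. If $W$ is psh on $\{|z^\circ|<100r\}$ and $0\le W\le1$, then
$$
\int_U|u|\,\D(\LL u[k-1],I,\LL W[m])\ls M(u)^{k/n}\Big(R^n\sum_j|B_j|\Big)^{m/n}.
$$
\end{lemma}

\begin{proof}
Let $g$ be the function that Lemma~\ref{potential} associates to the $B_j$. Set
$$
W_1=\rmax(W-2,3g),\qquad\phi=\rmax\big(|z^\circ|^2/(100r)^2-2,\,3g\big).
$$
Both equal $3g$ wherever $g\ge-1/4$. This includes the set $\{|z^\circ|\ge50r\}$ and a neighbourhood of $\partial\Omega$, so both extend to psh functions on $\overline\Omega$, and $-2\le\phi\le0$. Near $U$ we have $\LL W_1=\LL W$ and $\LL\phi\approx I$. By (D1) and (D3), the integral is at most a constant times
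$$
\int_\Omega(-u)\D(\LL u[k-1],\LL\phi,\LL W_1[m])=\int_\Omega(-\phi)\D(\LL u[k],\LL W_1[m]).
$$
By \eqref{bdry} this is at most $2c_\Omega\int_{\partial\Omega}(\partial_\nu u)^k(3\partial_\nu g)^m$. H\"older's inequality and \eqref{bdry} bound it by a multiple of $M(u)^{k/n}M(g)^{m/n}$.
\end{proof}

Finally we work on a single plane. Define the shell
$$
S=\{q\in\HH^k:1\le|q^\circ|\le2,\ |q^3|\le2R\},
$$
and for a psh function on $\HH^k$ put $e(u)=|u|\,\D(\LL u[k-1],I)$. The iteration in part (a) below follows B\l ocki \cite{bl}.

\begin{lemma}\label{plane}
Let $0<\sigma\le\kappa\ll1$. Let $u\le0$ be psh on $\{|q|<4R\}\subset\HH^k$, and suppose that $|u|\ls\min(1,\kappa/|q^\circ|)$.

{\rm(a)} Let $Y\subset B(0,C)\subset\R^k$ be measurable. If $u\le-1$ whenever $q^0\in\kappa Y$, $|q'|\le\sigma$ and $|q^3|\le R$, then
$$
\sigma^{2k\gamma}\kappa^k|Y|R^k\ls\int_Se(u)+R^{k-1}.
$$

{\rm(b)} If $Q\subset B(0,C)\subset\R^k$ is an ellipsoid centred at the origin, then
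$$
\int_{S\cap\widehat Q}e(u)\ls\kappa^k|Q|R^k.
$$
\end{lemma}

\begin{proof}
(a) Let $\chi=\chi_1(q^\circ)\chi_2(q^3/R)^2$, where each $\chi_i$ is a cutoff that equals $1$ on the unit ball and is supported in the ball of radius $2$. Let
$$
\psi=(|q'|^2+\sigma^2)^\gamma-5,\qquad g=\max(-u-\tfrac12,0).
$$
On the support of $\chi$ we have $-5\le\psi\le0$, and on the support of $g$ we have $\chi_1=1$. For $0\le j\le k$, put
$$
I_j=\int\chi g^{k+2-j}\,\D(\LL u[j],\LL\psi[k-j]).
$$
By \eqref{basic} and \eqref{power}, $\psi$ is psh and $\LL\psi\gs\sigma^{2\gamma-2}I$ where $|q'|\le\sigma$. Thus $I_0\gs\sigma^{2k\gamma}\kappa^k|Y|R^k$.

For $s\ge3$ we have $\LL g^s=s(s-1)g^{s-2}\Gamma u-sg^{s-1}\LL u$. The first term absorbs the cross terms in $\LL(\chi g^s)$, so that
$$
-\LL(\chi g^s)\le s\chi g^{s-1}\LL u+CR^{-2}I.
$$
In $I_j$ we move $\LL$ from one copy of $\psi$ to $\chi g^{k+2-j}$, using (D3). The support of $\chi$ is covered by $O(R^k)$ unit balls, so (D4) gives $I_j\ls I_{j+1}+R^{k-2}$ for $j<k$. Finally, $\LL\chi=\chi_2^2\LL\chi_1+O(R^{-1})$. By (D3) and (D4),
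$$
I_k\ls\int\chi\det\LL u=\int u\,\D(\LL\chi,\LL u[k-1])\ls\int_Se(u)+R^{k-1}.
$$

(b) Replacing $u$ by $\rmax(u,-C\kappa)$ does not change it near $S$, so we may assume that $|u|\ls\kappa$. Write $Q=\{|Tt|\le1\}$, so that $I(h)\ls|Th|^2$. Replace $I$ by $|Th|^2$ and change variables to $Tq$. The mixed determinant contributes a factor $(\det T)^2$ and the measure contributes $(\det T)^{-4}$, for a total $\approx|Q|^2$. The new region is covered by $O(R^k/|Q|)$ unit balls, and by (D4) each contributes $O(\kappa^k)$.
\end{proof}

\section{Geometric preliminaries}\label{geom}

Let $A^0,A^1,A^2$ be real $m\times m$ matrices. We call the map $A^0+\qi A^1+\qj A^2:\R^m\to\E^m$, and also its image, {\it admissible} if $\det(s_0A^0+s_1A^1+s_2A^2)$ is not a multiple of $|s|^2$. This is an open condition. Since $|s|^2$ is irreducible over $\C$, it holds whenever the determinant is a nonzero product of complex linear forms.

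The proof of the next lemma adapts the finiteness argument for Brascamp--Lieb constants in \cite{bcct}.

\begin{lemma}\label{thin}
Let $V\subset\E^m$ be admissible. There is a nonnegative quadratic form $N$ on $\E^m$, with null space $V$, such that the function $N(z^\circ)$ satisfies
$$
\LL N>0,\qquad\Gamma N\le(1+\gamma)N\LL N.
$$
When $V$ ranges over a compact set of admissible subspaces, we can arrange that $N\approx\dist(\cdot,V)^2$ and $\LL N\approx I$ uniformly.
\end{lemma}

\begin{proof}
The space $V$ has dimension $m$. Let $U_0$ be its orthogonal complement in $\E^m$, of dimension $2m$. We claim that
\begin{equation}\label{stable}
\dim_\HH(\HH U)\ge\tfrac12\dim_\R U\qquad\text{for all subspaces }U\subset U_0.
\end{equation}
The determinant is nonzero at some complex zero of $s_0^2+s_1^2+s_2^2$. The real and imaginary parts of that zero are orthogonal and of equal length. Rotations of $\E^1$ have the form $z\mapsto\alpha z\beta$, and applying one to every coordinate maps quaternionic subspaces to quaternionic subspaces. So we may assume that $A^0+\sqrt{-1}A^2$ is invertible.

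Suppose that $\xi$ and $\qj\xi=-\xi^2+\qj\xi^0-\qk\xi^1$ both lie in $U_0$. Then $\xi^1=0$ and $(A^0+\sqrt{-1}A^2)^T(\xi^0-\sqrt{-1}\xi^2)=0$, so $\xi=0$. Thus $U\cap\qj U=0$, which gives \eqref{stable}.

For a basis $\xi_1,\dots,\xi_{2m}$ of $U_0$ with unit volume, let $H(v)=\sum|v\xi_i^*|^2$. By the singular value decomposition, $H=\sum c_i|v\epsilon_i^*|^2$, where the $\epsilon_i$ are orthonormal, $c_1\ge\dots\ge c_{2m}>0$ and $\prod c_i=1$. By \eqref{stable} there are indices $i_l\le2l-1$, for $1\le l\le m$, such that the $\epsilon_{i_l}$ are independent over $\HH$. As the set of orthonormal bases is compact, we can choose them so that $\det\sum_l|v\epsilon_{i_l}^*|^2\gs1$. Hence $\det H\gs\prod_lc_{2l-1}\ge1$.

Thus $\log\det H$ is bounded below as a function of the change of basis in $SL_{2m}(\R)$. So there are bases at which its gradient, in an invariant metric, is as small as we like. Let $G$ be the Gram matrix of the $\xi_i$ in the dual norm
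$$
\|\xi\|_H^2=\sup_v\frac{\langle v,\xi\rangle^2}{H(v)}=\sup_v\frac{|v\xi^*|^2}{H(v)}.
$$
The derivative of $\log\det$ at $H$ in the direction $|v\xi^*|^2$ is $\|\xi\|_H^2$. Therefore $\operatorname{tr}G=m$, and the gradient is twice the traceless part of $G$. We choose a basis with $G<\frac{1+\gamma}2\mathrm{Id}$.

Set $N(z)=\sum\langle z,\xi_i\rangle^2$, so that $\LL N=2H$. With $\xi=\sum\langle z,\xi_i\rangle\xi_i$, we have
$$
\Gamma N=4|v\xi^*|^2\le4\|\xi\|_H^2H\le(1+\gamma)N\LL N.
$$
The inequalities $H>0$ and $G<\frac{1+\gamma}2\mathrm{Id}$ persist under small changes of the $\xi_i$. This gives the uniformity.
\end{proof}

From now on, points of $\HH^n$ are $z=(q,x)\in\HH^k\times\HH^m$, and tangent vectors are $(h,y)$. A real affine plane is the graph of $\ell(t)=tX+\beta$, where $X$ is a real $k\times m$ matrix and $\beta\in\R^m$. We extend $\ell$ to $\HH^k$ by the same formula.

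\begin{lemma}\label{local}
Given a compact set of admissible subspaces, there is an $\epsilon_0>0$ with the following property. Let $V$ belong to the set, let $q_0\in\E^k$ with $|q_0|\le2$, and let $\|h\|=|Th|$ with $T$ real and invertible. Let $\mathcal F$ be a nonempty family of real planes with coefficients $O(1)$. Suppose that any two members $\ell,\tilde\ell$ satisfy
\begin{equation}\label{flat}
\dist(\zeta,V)\le\epsilon_0|\zeta|,\qquad|h(X-\tilde X)|\le\epsilon_0\|h\||\zeta|\quad\text{for all }h,
\end{equation}
where $\zeta=\ell(q_0)-\tilde\ell(q_0)$.

Then for $0<\sigma<1$ there is a smooth function $W(z^\circ)$, supported where $\|q^\circ-q_0\|\le2$, such that $0\le W\ls1$ and $\LL W(h,y)\ge-C\|h\|^2$ for $|z^\circ|\ls1$. Moreover,
$$
\LL W(h,y)\ge c\sigma^{2\gamma-2}|y-hX|^2-C\|h\|^2
$$
whenever $\ell\in\mathcal F$, $\|q^\circ-q_0\|\le1$ and $|x^\circ-\ell(q^\circ)|\le\sigma$.
\end{lemma}

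\begin{proof}
Let $\Pi$ be the orthogonal projection onto $V$. By \eqref{flat}, a plane in $\mathcal F$ is determined by $s=\Pi\ell(q_0)$, and both $\ell(q_0)-s$ and $X$ are Lipschitz functions of $s$. Extend them coordinate by coordinate to all of $V$, using a $\|\cdot\|$--orthonormal basis of $\R^k$ for $X$. We obtain functions $\beta(s)$ and $X(s)$, such that $\beta$ is $O(\epsilon_0)$--Lipschitz and $hX$ is $O(\epsilon_0\|h\|)$--Lipschitz. Put
$$
\Phi(q,s)=s+\beta(s)+(q^\circ-q_0)X(s).
$$
With $N$ as in Lemma~\ref{thin}, write $|x|_N^2=N(x)+|\Pi x|^2$. We use a regularised distance in the manner of \cite{dfm}:
$$
\Psi(q,x)=\int_V\big(\sigma^2+|x^\circ-\Phi(q,s)|_N^2\big)^{-(m+2)/2}\,ds.
$$

Fix $(q,x)$ with $\|q^\circ-q_0\|\le2$. As $\Phi(q,s)-s$ is $O(\epsilon_0)$--Lipschitz in $s$, there is an $s_0$ with $\Pi(x^\circ-\Phi(q,s_0))=0$. Let $d^2=\sigma^2+N(x^\circ-\Phi(q,s_0))$. Then
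\begin{equation}\label{size}
\sigma+|x^\circ-\Phi(q,s)|\approx d+|s-s_0|.
\end{equation}
Taking $s$ to come from a member of $\mathcal F$ shows that $d\ls1$ when $|z^\circ|\ls1$.

Keep $q$ and $s_0$ fixed, and replace $\Phi(q,s)$ by $\Phi(q,s_0)+s-s_0$. As a function of $x$, the integral becomes a constant multiple of $(\sigma^2+N(x^\circ-\Phi(q,s_0)))^{-1}$. At our point, the replacement changes its $x$--derivatives of order $j\le2$ by at most a constant times
$$
\int_V\epsilon_0|s-s_0|(d+|s-s_0|)^{-m-3-j}\,ds\ls\epsilon_0d^{-2-j}.
$$
So, by \eqref{power}, the function $w=\Psi^{-\gamma}\approx d^{2\gamma}$ satisfies $\LL w(0,y)\gs d^{2\gamma-2}|y|^2$, provided that $\epsilon_0$ is small.

Write $(h,y)=(h,hX(s_0))+(0,y_0)$. Moving along the first vector changes $x^\circ-\Phi(q,s)$ by $O(\|h\||s-s_0|)$. By \eqref{size}, a derivative of $w$ in that direction costs a factor $O(\|h\|)$. A derivative along $(0,y_0)$ costs $O(|y_0|/d)$. The same bounds hold after multiplication by $\qi$, $\qj$ or $\qk$.

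Let $W=\chi^2w$, where $\chi$ is a fixed cutoff in the variable $T(q^\circ-q_0)$, equal to $1$ on the unit ball and supported in the ball of radius $2$. All of the cross terms are $O(d^{2\gamma}\|h\|\,\chi|y_0|/d)$, and absorbing them gives
$$
\LL W(h,y)\ge d^{2\gamma}\big(c\chi^2|y_0|^2/d^2-C\|h\|^2\big).
$$
Finally, if $|x^\circ-\ell(q^\circ)|\le\sigma$, then \eqref{size} gives $d\approx\sigma$ and $|s-s_0|\ls\sigma$. Hence $|y_0-(y-hX)|\ls\sigma\|h\|$, and the lemma follows.
\end{proof}

We now describe the families to which this will be applied. Let $X$ be a polynomial map from a cube in $[0,1]^m$ to the $k\times m$ matrices, with bounded degree and bounded $C^2$ norm. Let $A_a(h)$ be the derivative of $a\mapsto hX(a)$. Then $\det A_a(t)$ is the focal form of the plane $\{(t,tX(a))\}$. Let $\de\le\eta\ll1$. We consider three types of $X$, each with an exponent $p\ge n/k$.

\smallskip
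{\it Type 1.} Here $k=2$ and $p=n/2\ge2$. The pencils $A_a$ lie in a fixed compact set of pencils that satisfy the hypothesis of Theorem~\ref{planes}. Splitting off the simple real eigenvalues, we find real matrices $P,P'$, depending on $a$, such that
\begin{equation}\label{split}
PA_a(t)P'=\operatorname{diag}(\tau_1(t),\dots,\tau_l(t))\oplus A'(t).
\end{equation}
This can be done continuously near any one pencil. By compactness, $P$, $P'$ and their inverses are bounded, the $\tau_i$ are uniformly transverse unit linear forms, and $|A'(t)\dot a|\approx|t||\dot a|$.

\smallskip
{\it Type 2.} Here $p=n/k$, and the $A_a$ lie in a fixed compact set on which the hypothesis of Theorem~\ref{kplanes} holds.

\smallskip
{\it Type 3.} Here $X$ is linear, and its coefficients are within $\eta^2$ of those of a fixed block diagonal family $A$. The $i$th block of $A(t)$ has size $m_i\in\{1,2\}$. It is multiplication by a nonzero linear form $\tau_i(t)$, with values in $\R$ or in $\C=\R^2$. We take $p=p_A$.

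\smallskip
Let $\mathcal D$ be a union of $\de$--separated $\de$--cubes in the domain of $X$. Let $b:\mathcal D\to\R^m$ be $O(1)$ and constant on each cube. Put
$$
\kappa=\de^3,\qquad\sigma=\kappa\de,\qquad\ell_a(q)=qX(a)+\kappa b(a).
$$
We call $(q,a)\in S\times\mathcal D$ {\it regular} if the least singular value of $A_a(q^\circ):\R^m\to\E^m$ is at least $\eta$. Let $J(q,a)$ be the product of the singular values. We say that $(q,x)$ is {\it near} $\ell_a$ if $|x^\circ-\ell_a(q^\circ)|\le\sigma$.

\begin{lemma}\label{global}
Let $X$ be of Type 1, 2 or 3, and let $r\approx1$.

{\rm(a)} There is a psh function $W$ on $\{|z^\circ|<100r\}$, with $0\le W\le1$, such that
$$
\LL W(h,y)\gs\sigma^{4\gamma-2}|y-hX(a)|^2
$$
at $(q,x)$, whenever $(q,a)$ is regular and $(q,x)$ is near $\ell_a$.

{\rm(b)} For each $(q,x)$, the integral of $J(q,a)$ over the set of such $a$ is $\ls\sigma^m$.
\end{lemma}

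\begin{proof}
{\it Step 1: the tangent spaces.} Consider $q\in S$ and $a$ such that the least singular value of $A_a(q^\circ)$ is at least $\eta/2$. We claim that the images of these maps lie in a fixed compact set of admissible subspaces.

In Type 2 this is the hypothesis. In Type 1, divide the $i$th column in \eqref{split} by $|\tau_i(q^\circ)|$, which does not change the image. The resulting maps lie in a compact set, throughout which the determinant is a nonzero product of complex linear forms. In Type 3 we normalise the blocks in the same way. The perturbation then has size $O(\eta)$, and admissibility is an open condition.

{\it Step 2: a metric on the shell.} For $1/2\le|q^\circ|\le3$ we define norms $\|h\|_q\gs|h|$, depending only on $q^\circ$. We also define a psh function $W_0(q^\circ)\ge0$, bounded on bounded sets. They will satisfy
\begin{equation}\label{metric}
|A_a(h)\dot a|\ls\|h\|_q\big(|A_a(q^\circ)\dot a|+\eta|\dot a|\big),\qquad\LL W_0(h)\gs\eta^{2\gamma}\|h\|_q^2.
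\end{equation}
In Type 2, take $\|h\|_q=|h|$ and $W_0=|q^\circ|^2$. In Type 3, take
$$
\|h\|_q^2=|h|^2+\sum_i\frac{|\tau_i(h)|^2}{\eta^2+|\tau_i(q^\circ)|^2},\qquad W_0=|q^\circ|^2+\sum_i\big(\eta^2+|\tau_i(q^\circ)|^2\big)^\gamma.
$$
The $i$th block of $A(h)$ multiplies lengths by $|\tau_i(h)|$. Together with \eqref{basic} and \eqref{power}, this gives \eqref{metric}.

In Type 1, take $\|h\|_q^2=h(\eta^2\mathrm{Id}+G)^{-1}h^*$, where $G$ is the Gram matrix of $q_1^\circ,q_2^\circ\in\R^3$. At a given point, rotate $\R^2$ so that $q_1^\circ\perp q_2^\circ$ and $|q_1^\circ|\ge|q_2^\circ|$. Writing $A_a(t)=t_1A_1+t_2A_2$ in these coordinates, we have
$$
\|h\|_q^2=\sum_j\frac{|h_j|^2}{\eta^2+|q_j^\circ|^2},\qquad|A_a(q^\circ)\dot a|^2=\sum_j|q_j^\circ|^2|A_j\dot a|^2.
$$
This gives the first inequality in \eqref{metric}.

For the second, let $N=\eta^2+|q_1^\circ\times q_2^\circ|^2$, which is unchanged by the rotation. At our point $N\approx\eta^2+|q_2^\circ|^2$. As a function of $q_2$, it is $\eta^2$ plus $|q_1^\circ|^2$ times the squared distance of $q_2^\circ$ from a line. So $\LL N^\gamma(0,h_2)\gs N^{\gamma-1}|h_2|^2$ by \eqref{power}. A derivative of $N^\gamma$ in $q_1$ costs $O(1)$, and one in $q_2$ costs $O(N^{-1/2})$. Let $\chi$ equal $1$ on $1/2\le|q^\circ|\le3$ and be supported in $1/4\le|q^\circ|\le4$. Absorbing cross terms as before, we get
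$$
\LL(\chi^2N^\gamma)\ge c\chi^2N^{\gamma-1}|h_2|^2-C|h|^2.
$$
Thus $W_0=\chi^2N^\gamma+C'|q^\circ|^2$ has the required properties.

In all three types the norms are slowly varying: $\|\cdot\|_q\approx\|\cdot\|_{q_0}$ when $\|q^\circ-q_0\|_{q_0}$ is small. Let $K$ be a large constant, to be chosen below. By \cite[Section~1.4]{ho}, we can cover $\{1\le|q^\circ|\le2\}$ by balls $\{K\|q^\circ-q_0\|_{q_0}\le1\}$, centred in this set, whose doubles have bounded overlap. Suppose that $q^\circ$ lies in such a ball and that $(q,a)$ is regular. By \eqref{metric}, the least singular value of $A_a(q_0)$ is at least $\eta/2$, and $J(q,a)\approx J(q_0,a)$.

{\it Step 3: flat pieces.} Fix one ball. Let $h^{(1)},\dots,h^{(k)}$ be a $\|\cdot\|_{q_0}$--orthonormal basis of $\R^k$, and consider the polynomial embedding
$$
F(a)=\big(q_0X(a),\,h^{(1)}X(a),\dots,h^{(k)}X(a),\,\eta a\big).
$$
We restrict it to those $a$ for which the least singular value of $A_a(q_0)$ is at least $\eta/2$. By \eqref{metric}, the length of $dF(a)\dot a$ is comparable to the length of its first component $A_a(q_0)\dot a$.

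We use a theorem of Kurdyka and Parusi\'nski \cite{kp}. Every semialgebraic set in $\R^d$ can be partitioned into pieces, whose number is bounded in terms of its complexity, such that any two points of a piece are joined within it by a piecewise smooth arc of length at most $M_d$ times their distance. Here $M_d$ depends only on $d$.

First split the image of $F$ into $O(1)$ semialgebraic sets, on each of which the tangent space varies by at most a small constant $\epsilon_1$. Then apply the theorem to each set. Integrating along the arcs, we see that every chord of a piece makes an angle $O(\epsilon_1)$ with one fixed tangent space of that piece. Let $V$ be the projection of this tangent space to the first component. For $a,\tilde a$ in the piece, the vector $\zeta_0=q_0(X(a)-X(\tilde a))$ then satisfies
$$
\dist(\zeta_0,V)\ls\epsilon_1|\zeta_0|,\qquad|h(X(a)-X(\tilde a))|\ls\|h\|_{q_0}|\zeta_0|,\qquad\eta|a-\tilde a|\ls|\zeta_0|.
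$$
The constants here do not depend on $\epsilon_1$ or $K$. If also $a,\tilde a\in\mathcal D$, then
$$
\kappa|b(a)-b(\tilde a)|\ls\kappa\de^{-1}|a-\tilde a|\ls\de|\zeta_0|,
$$
so the translations are negligible. We choose $\epsilon_1$ small and $K$ large. The planes $\ell_a$ of each piece then satisfy \eqref{flat}, with the norm $K\|\cdot\|_{q_0}$.

{\it Step 4: conclusion.} Lemma~\ref{local} gives a function for each ball and each piece. Let $W_1$ be their sum. By bounded overlap, $W_1\ls1$ and the negative terms in $\LL W_1$ add up to $O(\|h\|_q^2)$. By \eqref{metric}, the function $W=c(W_0+c\eta^{2\gamma}W_1)$ satisfies (a) when $c$ is small, since $\eta\ge\sigma$.

For (b), fix a ball containing $q^\circ$, and fix a piece. Let $\Pi$ be the orthogonal projection onto its subspace $V$. On the piece, $a\mapsto\Pi q_0X(a)$ is injective and has Jacobian $\approx J(q_0,a)$. By \eqref{flat}, it sends the $a$ for which $(q,x)$ is near $\ell_a$ into a ball of radius $O(\sigma)$ in $V$. A change of variables gives (b).
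\end{proof}

It remains to measure the sets on which the planes focus. Below, $Q$ always denotes an ellipsoid in $\R^k$ of bounded diameter, centred at the origin.

\begin{lemma}\label{strata}
For each $a\in\mathcal D$, the $q$ for which $(q,a)$ is not regular lie in $O(1)$ sets $\widehat Q$ with $|Q|\ls\eta$. The regular pairs fall into $O(\log^m(1/\de))$ classes. For each class there are positive numbers $\omega$ and $J_0$, with $\omega^{p-1}\ls J_0$, such that:
\begin{enumerate}
\item[(i)] $J(q,a)\gs J_0$ throughout the class;
\item[(ii)] for each $a$, the $q$ in the class lie in $O(1)$ sets $\widehat Q$ with $|Q|\ls\omega$;
\item[(iii)] the points $z=(q,x)$ near $\ell_a$, with $(q,a)$ in the class and $|z^3|\le C_0R$, are covered by sets $\widehat B_j$, where $B_j\subset B(0,C)$ and $\sum|B_j|\ls\omega J_0|\mathcal D|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $a_0$ be the centre of the cube of $\mathcal D$ that contains $a$. If $(q,x)$ is near $\ell_a$, then
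\begin{equation}\label{taylor}
x^\circ-q^\circ X(a_0)=A_{a_0}(q^\circ)(a-a_0)+O(\de^2).
\end{equation}
For (iii) it suffices to find $O(1)$ ellipsoids of volume $\ls\omega J_0\de^m$ for each cube.

In Type 2 every pair is regular. We use one class, with $\omega=J_0=1$.

In Type 1, the singular values of $A_a(q^\circ)$ are comparable to the numbers $|\tau_i(q^\circ)|$ and to $1$, by \eqref{split}. At most one of them is small. This proves the first assertion. We classify the regular pairs by the dyadic size $\rho$ of the least singular value, and take $\omega=J_0=\rho$. Then $\omega^{p-1}\ls J_0$ because $p\ge2$, and (i) and (ii) hold.

If $\rho\approx1$, then (iii) is immediate from \eqref{taylor}. Otherwise, since $\de\ls\rho$, one of the forms $\tau_i$ belonging to $a_0$ has $|\tau_i(q^\circ)|\ls\rho$. The left side of \eqref{taylor} is $O(\de)$, and after we apply $P$ its $i$th coordinate is $O(\rho\de)$. These conditions define an ellipsoid of volume $\ls\rho\cdot\rho\de^m$.

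In Type 3, an irregular pair has $|\tau_i(q^\circ)|\ls\eta$ for some $i$. We classify the regular pairs by the dyadic sizes $\rho_i\gs\eta$ of the $|\tau_i(q^\circ)|$. Relabel the blocks so that $\rho_1\le\rho_2\le\cdots$. Let $d_i$ be the codimension of $\ker\tau_1\cap\dots\cap\ker\tau_i$, with $d_0=0$, and set
$$
\omega=\prod_i\rho_i^{d_i-d_{i-1}},\qquad J_0=\prod_i\rho_i^{m_i}.
$$
The ellipsoid $Q=\{|t|^2+\sum|\tau_i(t)|^2/\rho_i^2\le C\}$ has volume $\ls\omega$. The $i$th block of \eqref{taylor} is $O(\rho_i\de)$. This gives (i)--(iii). By the definition of $p_A$, we have $m_1+\dots+m_i\le(p-1)d_i$ for all $i$. Summation by parts now yields $\omega^{p-1}\ls J_0$.
\end{proof}

\section{The main argument}\label{main}

All three theorems rest on the following lemma.

\begin{lemma}\label{key}
Let $X$ be of Type 1, 2 or 3, and let $\mathcal D$ and $b$ be as above. Let $E\subset B(0,C)\subset\R^n$ be a union of $\de$--cubes from a grid. Suppose that
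$$
Y_a=\{t\in\R^k:(t,tX(a)+b(a))\in E\}
$$
has measure at least $\lambda$ for every $a\in\mathcal D$. Then, for every $\epsilon>0$,
$$
\lambda\le C_\epsilon\de^{-\epsilon}\Big(\big(|E|/|\mathcal D|\big)^{1/p}+\eta\Big).
$$
\end{lemma}

\begin{proof}
Surround each cube of $\kappa E$ by a ball of radius $C\sigma$, and apply Lemma~\ref{potential} to these balls, with $r\approx\kappa$. We obtain a psh function $u$ with
\begin{equation}\label{mass}
M(u)\ls R^n\kappa^n|E|,\qquad|u|\ls\min(1,\kappa/|z^\circ|).
\end{equation}
Let $\mathcal W=\{w\in\HH^m:|w^\circ|\le\sigma,\ |w^3|\le R\}$, so that $|\mathcal W|\approx\sigma^{3m}R^m$. For $a\in\mathcal D$ and $w\in\mathcal W$, define
$$
u_{a,w}(q)=u(q,\ell_a(q)+w).
$$
If $C_0$ is large enough, this is defined for $|q|<4R$, and the points involved have $|z^3|\le C_0R$. It is psh, because $\ell_a$ is affine over $\HH$.

If $q^0\in\kappa Y_a$ and $|q'|\le\sigma$, then $(q,\ell_a(q)+w)^\circ$ is within $O(\sigma)$ of $\kappa E$, so $u_{a,w}(q)\le-1$. Lemma~\ref{plane}(a) therefore gives
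\begin{equation}\label{lower}
\sigma^{2k\gamma}\lambda\,\kappa^kR^k|\mathcal D|\ls\frac1{|\mathcal W|}\int_{\mathcal D}\int_{\mathcal W}\int_Se(u_{a,w})\,dq\,dw\,da+R^{k-1}.
\end{equation}
We split the integral according to Lemma~\ref{strata}. By Lemma~\ref{plane}(b), the irregular pairs contribute $O(\eta\,\kappa^kR^k|\mathcal D|)$. For the same reason, the contribution $\mathcal I$ of one class satisfies
\begin{equation}\label{first}
\mathcal I\ls\omega\,\kappa^kR^k|\mathcal D|.
\end{equation}

We now bound $\mathcal I$ a second time. Let $U=\bigcup\widehat B_j$ be as in Lemma~\ref{strata}(iii), and let $W$ be as in Lemma~\ref{global}(a). The real shear $(h,y)\mapsto(h,y+hX(a))$ preserves $\D$. So, for pairs in the class, (D2) and (D1) give
\begin{align*}
e(u_{a,w})(q)&=c|u|\,\D\big(\LL u[k-1],|h|^2,|y-hX(a)|^2[m]\big)\\
&\ls\sigma^{2m-4m\gamma}|u|\,\D(\LL u[k-1],I,\LL W[m]).
\end{align*}
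The right side is evaluated at $(q,x)$, where $x=\ell_a(q)+w$, and it does not otherwise depend on $a$.

Change variables from $w$ to $x$, and integrate first in $a$. By Lemma~\ref{global}(b), the relevant $a$ have measure $\ls\sigma^m/J_0$. As $|\mathcal W|\approx\sigma^{3m}R^m$, we obtain
$$
\mathcal I\ls\sigma^{-4m\gamma}J_0^{-1}R^{-m}\int_U|u|\,\D(\LL u[k-1],I,\LL W[m]).
$$
By Lemma~\ref{holder} and \eqref{mass},
\begin{align*}
\mathcal I&\ls\sigma^{-4m\gamma}J_0^{-1}R^{-m}\big(R^n\kappa^n|E|\big)^{k/n}\big(R^n\omega J_0|\mathcal D|\big)^{m/n}\\
&=\sigma^{-4m\gamma}\,\omega\Big(\frac{|E|}{\omega J_0|\mathcal D|}\Big)^{k/n}\kappa^kR^k|\mathcal D|.
\end{align*}

Since $p\ge n/k$, we have $\min(1,\theta^{k/n})\le\theta^{1/p}$ for all $\theta>0$. Combining the last estimate with \eqref{first}, we get
$$
\frac{\mathcal I}{\kappa^kR^k|\mathcal D|}\ls\sigma^{-4m\gamma}\Big(\frac{\omega^{p-1}}{J_0}\cdot\frac{|E|}{|\mathcal D|}\Big)^{1/p}\ls\sigma^{-4m\gamma}\Big(\frac{|E|}{|\mathcal D|}\Big)^{1/p}.
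$$
Sum over the classes, divide \eqref{lower} by $\kappa^kR^k|\mathcal D|$, and let $R\to\infty$. Since $\sigma=\de^4$ and $\gamma$ is arbitrarily small, the lemma follows.
\end{proof}

\section{Proof of Theorems \ref{planes}, \ref{kplanes} and \ref{linear}}\label{proofs}

We now write $\de_0$ for the thickness of the plates, and we assume that it is a small power of $2$. By compactness, it suffices to treat a piece of $\M$ consisting of planes $\{(t,tX(a))\}$, with $a$ in a cube and $X$ smooth.

We make the usual reductions. Plates have bounded diameter, so we may assume that $f\ge0$ is supported in a unit ball. We may replace $f$ by its averages over dyadic $\de_0$--cubes. Only $O(\log(1/\de_0))$ dyadic levels of $f$ and of $f^*_{\de_0}$ then matter. So it suffices to prove that
\begin{equation}\label{weak}
\lambda^p\,|\{a:(\chi_E)^*_{\de_0}\ge\lambda\}|\le C_\epsilon\de_0^{-\epsilon}|E|,
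\end{equation}
where $E\subset B(0,C)$ is a nonempty union of such cubes. We may assume that $\lambda\ge\de_0^n$, since \eqref{weak} is trivial otherwise. Set $\eta=\de_0^{n+1}$.

For Theorems~\ref{planes} and~\ref{kplanes}, cut the parameter cube into cubes of side about $\de_0^\epsilon$. On each, replace $X$ by its Taylor polynomial of degree $\lceil1/\epsilon\rceil$. This moves the planes by $O(\de_0)$. The hypotheses are open, so the polynomials are of Type 1 or Type 2, with uniform constants. Summing over the cubes costs $\de_0^{-m\epsilon}$, so it suffices to treat one of them.

In all three theorems, let $\mathcal D_0$ be the union of the dyadic $\de_0$--cubes that meet the set in \eqref{weak}. Add to $E$ all cubes within distance $C\de_0$ of it. For each cube of $\mathcal D_0$, one bounded translation $b$ now gives $|Y_a|\gs\lambda$ for all $a$ in that cube.

For Theorems~\ref{planes} and~\ref{kplanes}, take $\de=\eta$. Let $\mathcal D$ be a union of $\de$--separated $\de$--cubes that fills a fixed proportion of $\mathcal D_0$. Apply Lemma~\ref{key}. As $\eta\le\de_0\lambda$, the term $\eta$ can be absorbed, and \eqref{weak} follows.

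For Theorem~\ref{linear}, we conjugate the commuting matrices to real block upper triangular form, with $l$ diagonal blocks as in Type 3. For $0<\theta<1$, let $G_\theta$ multiply the $i$th block of coordinates by $\theta^{i-l}$. Then the off-diagonal blocks of $G_\theta^{-1}A(t)G_\theta$ are $O(\theta|t|)$.

Take $\theta=\eta^3$, and apply the contraction $G_\theta^{-1}$ to both $a$ and $x$. The family is now of Type 3. The sets $Y_a$ and the ratio $|E|/|\mathcal D_0|$ are unchanged. The new sets $E$ and $\mathcal D_0$ are unions of cubes of side $\de=\de_0\theta^m$. Choosing $\mathcal D$ as before, we obtain \eqref{weak} for $p=p_A$. Larger $p$ follow by interpolation with $L^\infty$. The necessity of $p\ge p_A$ is proved in the next section. \hfill$\square$

\begin{proof}[Proof of Corollary~\ref{dim}]
We follow the argument of \cite{bo}. Let $0<s'<s$. There are $c>0$ and a relatively compact set of $\pi$, of positive outer measure, for which $F$ meets a unit disc parallel to $\pi$ in $s'$--dimensional Hausdorff content at least $c$.

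Cover $F$ by small balls, and let $F_j$ be the union of the doubles of the balls of radius about $2^{-j}$. By the pigeonhole principle, there is a $j$ such that $(\chi_{F_j})^*_{2^{-j}}\gs j^{-2}2^{-j(k-s')}$ on a set of measure $\gs j^{-2}$. Then $K(n/k)$ gives $|F_j|\ge c_\epsilon2^{-j(n-ns'/k+\epsilon)}$. So at least $c_\epsilon'2^{j(ns'/k-\epsilon)}$ of the balls have radius about $2^{-j}$, as required.
\end{proof}

\section{Sharpness}\label{sharp}

The exponent $n/k$ in Theorems~\ref{planes} and~\ref{kplanes} is sharp by the example of a $\de$--ball.

To finish the proof of Theorem~\ref{linear}, fix $L$ and a small $\rho>0$. In the triangular coordinates, let
$$
\mathcal D=\rho^mG_\rho[0,1]^m,\qquad Y=\{t:|t|\le1,\ \dist(t,L)\le\rho\}.
$$
For $t\in Y$, we have $A(t)\mathcal D\subset\rho^mG_\rho\mathcal B$. Here $\mathcal B$ is a box centred at the origin, with $m_L$ sides of length $C\rho$ and the others of length $C$. Take $E=Y\times2\rho^mG_\rho\mathcal B$ and $\de=\rho^{m+2}$. Then $(\chi_E)^*_\de\gs\rho^{\codim L}$ on $\mathcal D$, while $|E|\approx\rho^{\codim L+m_L}|\mathcal D|$. So $K(p)$ forces $p\codim L\ge\codim L+m_L$.

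Next we show that, for $k\ge3$, the hypothesis of Theorem~\ref{kplanes} cannot be weakened to the absence of real zeros. Let $E_1,\dots,E_{k+1}$ be anticommuting real matrices whose squares are the identity, and let $J$ be rotation by a right angle in $\R^2$. Put $A_j=E_j\otimes\mathrm{Id}$ for $j\le k$, and $B=\frac12E_{k+1}\otimes J$. Then
$$
A(t)^2=|t|^2\,\mathrm{Id},\qquad(A(t)+B)^2=(|t|^2-\tfrac14)\,\mathrm{Id}.
$$
So the focal form vanishes only at the origin, but $A(t)+B$ has rank at most $m/2$ on the sphere $|t|=1/2$.

Translate the plane with parameter $a\in[0,1]^m$ by $Ba$. The parts of these planes over the sphere lie in a semialgebraic set of codimension at least $1+m/2$. Its $C\de$--neighbourhood $E$ has $|E|\ls\de^{1+m/2}$ and $(\chi_E)^*_\de\gs\de$. Hence $K(p)$ requires $p\ge1+m/2$, which exceeds $n/k$.

\section{Final remarks}

We justify the statement about almost every tangent space that follows Theorem~\ref{kplanes}. Consider the tuples $(A_1,\dots,A_k)$ with $\det A(t)\ne0$ for all real $t\ne0$. They form an open set, which is nonempty when $k$ is at most the Radon--Hurwitz number of $m$. For them the hypothesis is automatic when $\Lambda$ has rank one or two, since the form then splits into complex linear factors.

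For a fixed $\Lambda$ of rank three, parametrise the complex conic $|s|^2=0$ by $\zeta$. Failure means that a matrix polynomial of degree two in $\zeta$, whose coefficients range freely over the complexified triples, has identically zero determinant. Now multiplication by $\sum_{i=0}^{2m}c_i\zeta^{i/m}$ on the field $\C(\zeta^{1/m})$ is such a matrix polynomial, and it is singular only when every $c_i$ vanishes. The cone of singular polynomials thus meets a subspace of dimension $2m+1$ only at the origin, so it has codimension at least $2m+1$. As $\Lambda$ depends on $3k\le2m$ parameters, the tuples that fail have measure zero.

Two cases are not settled here. The first is that of nonlinear families of planes at points where two real factors of $\Delta_\pi$ collide. The second is that of general families with $k\ge3$ whose focal forms have real zeros. In both, the images of $A_a(q^\circ)$ can approach subspaces that are not admissible, and Step 1 of Lemma~\ref{global} breaks down.

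When the $A_j$ are symmetric, $\M_A$ is the family of normal planes of a quadratic manifold of codimension $k$. It would be interesting to know whether the corresponding Fourier restriction estimates hold, particularly in codimension two. Our argument does not address them.

\end{document}
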